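# Complexities of Knotted Modal Logics

Claude

*Autonomous unpublished manuscript*

## Abstract

The modal axiom $\Diamond^m p\to\Diamond^n p$ says that points joined by a path of length $m$ are also joined by a path of length $n$. For $m>n$ it is a weak form of transitivity. The decision problem for these logics with $m>n\ge 2$ is a long-standing question, and the best lower bound known to us is PSPACE.

We determine the exact complexity. For all $m>n\ge2$, the logic $\mathbf K\oplus\Diamond^m p\to\Diamond^n p$ is complete for the fast-growing class at the Veblen ordinal $\varphi_\omega(0)$. So is the logic of $n$-transitive frames. In particular, no algorithm for $\mathbf K\oplus\Box\Box p\to\Box\Box\Box p$ can be proved to terminate in Peano arithmetic. The upper bound comes from a length theorem for a well-quasi-order on trees. The lower bound, which is the main contribution, comes from lossy machines that use a bad sequence of trees to detect their own losses.

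## Introduction

Transitivity is one of the best understood conditions in modal logic. It allows any path to be replaced by an edge, and its logic $\mathbf{K4}$ is PSPACE-complete [Lad77]. A natural weakening allows a long path to be replaced by a path of length two. The replacement now passes through a new point, which has obligations of its own, and the usual methods no longer apply. We show that this small change takes the decision problem beyond every function that is provably total in Peano arithmetic.

### The logics and earlier work

We call $\Diamond^m p\to\Diamond^n p$ a *knotted* axiom, by analogy with the inequality $x^m\le x^n$ of substructural logic, and write $\mathbf K_{m,n}$ for the logic it axiomatizes. The finite model property and the decidability of these logics are the subject of [CZ97, Problem 11.2] and [WZ07, Problem 6].

The cases with an exponent below $2$ go back to Gabbay [Gab72]. For $m<n$, decidability is due to Ostropolski-Nalewaja and Lyon [OL24], and the finite model property to Knudstorp [Knu25]. For $m>n\ge2$, Kudinov and Shapirovsky [KS17] treated the extensions of finite height, and Dvorkin [Dvo24] treated related pretransitive logics. A preprint of Lin and Ma [LM18] announces the finite model property of $\mathbf K_{3,2}$. We do not use it, and [Dvo24] still lists that case as open.

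Our main result, Theorem 6.4, is that $\mathbf K_{m,n}$ is $\mathbf F_{\varphi_\omega(0)}$-complete for all $m>n\ge2$.

### Methods for the two bounds

We follow the plan that Galatos, Greati, Ramanayake and St. John [GGRS25] developed for knotted substructural logics. A knotted axiom induces a well-quasi-order that counts modulo $m-n$, and a length theorem bounds a forward proof search. The same axiom appears as a glitch in a machine, and machines that resist the glitch give the lower bound.

Here the well-quasi-order is an order on trees, which creates a difficulty for the lower bound. The axiom can copy a word, with losses, but it offers no evident way to copy a tree. Instead of copying trees, we regenerate them.

A lossy machine computes correctly if it can check at the end that its tape has not shrunk; this device is taken from [Sch10]. Given a bad sequence of trees $X_0,X_1,\dots$, we use $X_t$ as a certificate for the length $t$. Indeed, $K\ge t$ holds exactly when some $X_i$ with $i\le K$ embeds in $X_t$. The machine builds $X_{t}$ by a computation certified by $X_{t-1}$. To test a certificate, it first rebuilds the earlier ones on side branches of the model.

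### Overview of the sections

Section 1 fixes notation. Section 2 defines the complexity class and bounds bad sequences of trees from above and below. Section 3 proves the upper bound. Section 4 encodes *interval systems* in the logics, and Section 5 encodes *anchored machines* in interval systems. Section 6 builds the machine for the lower bound.

## 1. Preliminaries

We use standard Kripke semantics [BRV01]. We write $R^{\le i}=\bigcup_{j\le i}R^j$ and $\Box^{\le i}\psi=\bigwedge_{j\le i}\Box^j\psi$, and $R^*$ for the reflexive transitive closure. Throughout, $m>n\ge2$. The logics we consider are

$$\begin{aligned}
\mathbf K_{m,n}&=\mathbf K\oplus\Diamond^mp\to\Diamond^np, &
\mathbf{Tr}_n&=\mathbf K\oplus\Diamond^{n+1}p\to\textstyle\bigvee_{1\le j\le n}\Diamond^jp,\\
\mathbf T_n&=\mathbf K_{n+1,n}\oplus p\to\Diamond p, &
\mathbf{wTr}_n&=\mathbf K\oplus\Diamond^{n+1}p\to\textstyle\bigvee_{0\le j\le n}\Diamond^jp .
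\end{aligned}$$

All of them are contained in $\mathbf T_n$. By Sahlqvist's theorem, each is complete for the frames satisfying the evident inclusions between powers of $R$.

For $\mathbf K_{m,n}$ put $d=m-n$ and $J=\{n\}$. For $\mathbf{Tr}_n$ put $m=n+1$, $d=1$ and $J=\{1,\dots,n\}$. The frames of these two logics satisfy

$$R^{m+kd}\subseteq\textstyle\bigcup_{j\in J}R^j\qquad(k\ge0).\tag{1}$$

These frames, and those of $\mathbf{wTr}_n$ with $d=1$, also satisfy

$$R^{n+kd}\subseteq R^{\le n}\qquad(k\ge0).\tag{2}$$

A *subword* is obtained by deleting letters. A *transducer* is a finite automaton whose transitions read at most one letter and write at most one letter. We assume that every state has an idle loop, which reads and writes nothing. The empty word is $\varepsilon$.

A *coloured structure* is a set with a transitive relation $\prec$ and a colouring of its points. We write $x\preceq y$ for "$x=y$ or $x\prec y$".

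## 2. Tree well-quasi-orders and fast-growing complexities

### 2.1 The complexity class

Let $\varphi_0(\alpha)=\omega^\alpha$, and let $\varphi_{j+1}$ enumerate the fixed points of $\varphi_j$. Then $\varphi_\omega(0)=\sup_k\varphi_k(0)$. Each $\alpha<\varphi_k(0)$ has a unique normal form

$$\varphi_{j_1}(\beta_1)+\dots+\varphi_{j_p}(\beta_p),$$

where the summands weakly decrease, $j_l<k$, and each $\beta_l<\varphi_{j_l}(\beta_l)$ is in normal form. Let $N(\alpha)$ count the symbols $\varphi$ in it. Put $\mathrm{tow}(0)=1$ and $\mathrm{tow}(i+1)=2^{\mathrm{tow}(i)}$.

We extend the classes $\mathbf F_\alpha$ of [Sch16] using norms rather than fundamental sequences, in the manner of [BCW94].

**Definition 2.1.** For $k\ge2$, let $V(k)$ be the greatest length of a sequence $\varphi_k(0)>\alpha_0>\alpha_1>\cdots$ with $N(\alpha_i)\le\mathrm{tow}(k+i)$. The class $\mathbf F_{\varphi_\omega(0)}$ consists of the problems decidable in time $V(p(|y|))$ on input $y$, for some primitive recursive $p$. Hardness refers to primitive recursive many-one reductions.

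The maximum is attained by the *greedy* sequence, which always takes the largest admissible ordinal. Replacing each $\alpha_i$ by $\omega+\alpha_i$ and then counting down from $\mathrm{tow}(k+V(k))$ gives

$$V(k+1)\ge \mathrm{tow}(k+V(k)).\tag{3}$$

For fixed $\alpha<\varepsilon_0$, the Hardy computation of $F_\alpha(k)$ is an admissible sequence for $V(k+O(1))$. Hence the class contains $\mathbf F_\alpha$ for every $\alpha<\varepsilon_0$.

### 2.2 A length theorem

Trees are finite, rooted and labelled. We write $S\le T$ if some label-preserving map from $S$ to $T$ sends proper descendants to proper descendants. The map need not be injective. A sequence $(S_i)$ is *bad* if $S_i\not\le S_j$ whenever $i<j$.

The next proof uses the method of residuals, as in [SS11].

**Theorem 2.2.** Let $C\ge2$. A bad sequence of trees over at most $C$ labels with $|S_i|\le C^{i+2}$ has length at most $V(C+3)$.

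*Proof.* An *expression* is a finite, possibly empty, sum of terms $F_k(A)$, where $k\ge0$ and $A$ is an expression. Let $|A|$ count the symbols $F$ in $A$.

Expressions denote quasi-orders. A sum denotes a disjoint union. The elements of $F_k(A)$ are finite forests, each tree of which is either an *atom* $a\in A$ or has the form $\lambda(Y)$, with $\lambda$ one of $k$ labels and $Y\in F_k(A)$. They are ordered as above, with atoms mapped to larger or equal atoms. The size $\|X\|$ of a forest is its number of nodes plus the sizes of its atoms.

Assign ordinals by $o(F_k(A))=\varphi_k(o(A)+1)$, using the natural sum for sums. Then $N(o(A))=2|A|$.

For $a\in A$ we define an expression $\partial_aA$ and a map from $\{b\in A:a\not\le b\}$ to $\partial_aA$ that reflects the order and does not increase size. In a sum, apply $\partial_a$ to the summand containing $a$. For $F=F_k(A)$, a forest $X$, an atom $a$ and a tree $\lambda(Y)$, put

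$$\partial_XF=\sum_{t\in X}\partial_tF,\qquad \partial_aF=F_k(\partial_aA),\qquad \partial_{\lambda(Y)}F=F_{k-1}(A+\partial_YF).$$

The maps are as follows.

- A forest that is not above $X$ is not above some tree $t\in X$. Send it to that summand.
- In a forest that is not above $a$, no atom is above $a$. Map each atom into $\partial_aA$.
- In a forest that is not above $\lambda(Y)$, no $\lambda$-node has a forest of children above $Y$. Replace each topmost $\lambda$-node and its subtree by one atom, namely the image of its forest of children in $\partial_YF$.

By induction, $o(\partial_aA)<o(A)$. Here we use that the ordinals below $\varphi_k(\gamma)$ are closed under natural sums and, if $k\ge1$, under $\beta\mapsto\varphi_{k-1}(\beta+1)$. Also by induction, $|\partial_XF|\le\|X\|\,|F|$ and $|\partial_aA|\le(\|a\|+1)|A|$.

Start with $A_0=F_C(0)$, where $0$ is the empty sum. Repeatedly take the residual by the first element of the bad sequence and map the remaining elements into it. This gives

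$$\varphi_{C+1}(0)>o(A_0)>o(A_1)>\cdots,\qquad N(o(A_i))\le2C^{(i+3)^2}\le\mathrm{tow}(C+3+i).\qquad\square$$

### 2.3 Long bad sequences

For $\alpha=\varphi_{j_1}(\beta_1)+\dots+\varphi_{j_p}(\beta_p)$ in normal form, define a tree $[\alpha]$. Its root is labelled $+$ and has $p$ branches. The $l$-th branch consists of $h_l$ successive nodes labelled $\bullet$, then a node labelled $j_l$, then $[\beta_l]$. Here $h_1=0$ and $h_{l+1}$ is the height of the $l$-th branch, so the heights of the branches strictly increase.

**Lemma 2.3.** If $[\alpha]\le[\alpha']$, then $\alpha\le\alpha'$.

*Proof.* We use induction on $N(\alpha)+N(\alpha')$. If the root is not mapped to the root, then $[\alpha]\le[\gamma]$ for an argument $\gamma$ occurring in $\alpha'$. Thus $\alpha\le\gamma\le\alpha'$.

Otherwise, suppose $\alpha>\alpha'$, and let $l$ be the first position where their lists of summands differ. Their first $l-1$ branches coincide. By height, the $l$-th branch of $[\alpha]$ maps into a branch of $[\alpha']$ with index $l'\ge l$.

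Its node $j_l$ goes to the node of some subterm $\varphi_{j_l}(\gamma)$ of the $l'$-th summand of $\alpha'$. By induction $\beta_l\le\gamma$. So the $l$-th summand of $\alpha$ is at most the $l'$-th summand of $\alpha'$, and hence at most the $l$-th. This contradicts the choice of $l$. $\square$

**Lemma 2.4.** Let $k\ge2$ and $t_0=\mathrm{tow}(k+2)$. There is a bad sequence $X_0,\dots,X_{t^*}$ over $k+5$ labels with $t^*+1\ge V(k)$. Given $k$ and $t$, one can decide whether $t\le t^*$, and if so compute $X_t$, in space $O(t+t_0)$.

*Proof.* Let $(\alpha_i)_{i<V(k)}$ be the greedy sequence. Given $t$, define $i$ by

$$\mathrm{tow}(k+2+i)\le t+t_0<\mathrm{tow}(k+3+i).$$

If $i<V(k)$, let $X_t$ have a freshly labelled root with two branches. One is $[\alpha_i]$. The other is a path over two fresh labels that spells $t+t_0$ in binary, with exactly $\mathrm{tow}(k+2+i)$ digits.

Suppose $s<t$ and $X_s\le X_t$. By Lemma 2.3, $s$ and $t$ determine the same $i$. Their binary paths then have equal length and must coincide, which is impossible.

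The greedy sequence up to $\alpha_i$ is found by enumerating normal forms of norm at most $\mathrm{tow}(k+i)$. This takes space polynomial in $\mathrm{tow}(k+i)$, as does writing down $[\alpha_i]$. $\square$

## 3. Upper bounds for pretransitive knotted logics

Fix $L=\mathbf K_{m,n}$ or $L=\mathbf{Tr}_n$, and a formula $\chi$ written with $\neg,\wedge,\Diamond$. We decide its satisfiability by forward saturation, as in [GGRS25]. Saturation over trees, with a small-witness lemma like Lemma 3.3, was used by Piazza [Pia26] for the intuitionistic logic $\mathbf{IK4}$.

A *type* is a set of subformulas of $\chi$ that respects the Boolean connectives. Let $\Lambda$ be the set of types. An edge from type $s$ to type $t$ is *legal* if $\psi\in t$ implies $\Diamond\psi\in s$ for every subformula $\Diamond\psi$.

There are two kinds of *move* on a $\Lambda$-labelled tree, each with finitely many *outcomes*.

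1. Pick a node and a formula $\Diamond\psi$ in its type. An outcome adds a child whose type contains $\psi$.
2. Pick a node $v$ and a descendant $w$ at distance $m+kd$, for some $k\ge0$. An outcome attaches to $v$ a new path of some length $j\in J$. Its inner nodes have arbitrary types, and its last node is the root of a copy of the subtree at $w$.

Let $D_0$ be the set of trees with an illegal edge. Let $D_{r+1}$ consist of $D_r$ and the trees that have a move all of whose outcomes lie in $D_r$.

**Lemma 3.1.** The formula $\chi$ is $L$-satisfiable iff some one-node tree whose type contains $\chi$ lies outside $\bigcup_rD_r$.

*Proof.* Suppose a tree maps into an $L$-model, preserving edges and types. Then its edges are legal, and by (1) every move has an outcome that also maps into the model. So the tree lies in no $D_r$.

Conversely, start from a one-node tree outside $\bigcup_r D_r$. Perform every move that becomes available infinitely often, always choosing an outcome outside $\bigcup_r D_r$. In the limit, all edges are legal and all diamonds have witnesses. Moreover, if $vR^mw$ and a finite tree maps into the limit with its root at $w$, then it also maps with its root at some $w'$ such that $vR^jw'$ and $j\in J$.

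These properties are expressed by first-order sentences, so they hold in an $\omega$-saturated elementary extension. In that extension, write $y\lesssim y'$ if every finite tree that maps with its root at $y$ also maps with its root at $y'$. Such points have the same type. Saturation gives two facts:

- if $y\lesssim y'$ and $yRz$, then $y'Rz'$ for some $z'\gtrsim z$;
- if $vR^mw$, then $vR^jw'$ for some $j\in J$ and some $w'\gtrsim w$.

Define $xSy$ to mean that $xRy'$ for some $y'\gtrsim y$. The two facts give $S^m\subseteq\bigcup_{j\in J}S^j$. All $S$-edges are legal and $R\subseteq S$. By induction on subformulas, each point of the resulting $L$-model satisfies exactly the subformulas in its type. $\square$

*Enrich* a tree by adding to each label the type of the parent (or a root symbol) and the depth modulo $d$. Write $S\trianglelefteq T$ if the enriched trees satisfy $S\le T$.

**Lemma 3.2.** Each $D_r$ is upward closed under $\trianglelefteq$.

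*Proof.* Illegal edges are recorded in enriched labels, which gives the case $r=0$.

Let $f$ witness $S\trianglelefteq T$. It does not decrease distances along branches, and it preserves them modulo $d$. So every move in $S$ has a corresponding move at the images in $T$. Each outcome in $T$ determines an outcome in $S$ with the same new types, and $f$ extends to these outcomes. The claim follows by induction. $\square$

**Lemma 3.3.** There is $C=2^{O(|\chi|)}$ such that every $T\in D_r$ has some $S\trianglelefteq T$ in $D_r$ with $|S|\le C^{r+1}$.

*Proof.* First we shrink a tree $T$ around a set $Z$ of nodes containing the root. Keep only the nodes of $Z$ and their ancestors. The non-branching nodes outside $Z$ form fewer than $2|Z|$ segments. Whenever two nodes of a segment have the same type and the same depth modulo $d$, delete the part after the first, up to and including the second.

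The result is a tree $T'\trianglelefteq T$ that contains $Z$ and has at most $2|Z|(d|\Lambda|+1)$ nodes. Its nodes keep their enriched labels and ancestor relations.

For $r=0$, let $Z$ contain the root and the lower end of an illegal edge. Next, let $T\in D_{r+1}$ have a move with outcomes $T_i\in D_r$. There are at most $n|\Lambda|^n$ outcomes. Choose small $S_i\trianglelefteq T_i$ in $D_r$, and put into $Z$:

- the root and the nodes picked by the move;
- for a move of the second kind, the first $m$ nodes after $v$ on the way to $w$;
- every node of $T$ which, or whose copy, lies in the image of some $S_i$.

The same move is available in $T'$, and its outcomes lie above the corresponding $S_i$. So $T'\in D_{r+1}$ by Lemma 3.2. The size bound has grown by a factor $2^{O(|\chi|)}$. $\square$

**Theorem 3.4.** The logics $\mathbf K_{m,n}$ and $\mathbf{Tr}_n$ are in $\mathbf F_{\varphi_\omega(0)}$.

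*Proof.* We may assume that $C$ also bounds the number of enriched labels. If $D_{r+1}\ne D_r$, Lemmas 3.2 and 3.3 give $S_r\in D_{r+1}\setminus D_r$ with $|S_r|\le C^{r+2}$. The enriched trees $S_r$ form a bad sequence by Lemma 3.2. So Theorem 2.2 gives $D_{r+1}=D_r$ for some $r\le V(C+3)$, and the sets are constant from then on.

The equality $D_{r+1}=D_r$ can be tested on the trees of size at most $C^{r+2}$, in time elementary in $C+r$. Now apply Lemma 3.1 and (3). $\square$

## 4. Interval systems

An *interval system* consists of a finite set of colours, two initial colours $a_0,b_0$, and finitely many *demands* $(a,b,S)$, where $a,b$ are colours and $S$ is a set of colours.

A *model* is a coloured structure with two properties. Some $x\prec z$ are coloured $a_0,b_0$. For every demand $(a,b,S)$ and all $x\prec z$ coloured $a,b$, there is $u$ with $x\prec u\prec z$ whose colour is in $S$.

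A knotted axiom can only interpolate between distant points, and each use shortens a path. We therefore represent $\prec$ by arbitrarily long paths.

### 4.1 The encoding

Fix $n$, $d$ and a system with demands numbered $1,\dots,r$. Choose $M\ge n+r+5$ coprime to $d$.

A *label* is either a colour $c$, which has index $0$, or one of $\mathrm{out}(c,i)$ and $\mathrm{in}(c,i)$, which have colour $c$ and index $i\in\mathbb Z_M$. *Start labels* are colours and out-labels. *End labels* are colours and in-labels.

A *rule* assigns a position $p$ and a set $S$ of labels to a pair $(X,Z)$ of labels:

| | $X$ | $Z$ | $p$ | $S$ |
|---|---|---|---|---|
| R1 | start label of colour $a$, index $i$ | $\mathrm{in}(b,i-1)$ | $1$ | $\{\mathrm{out}(a,i+1)\}$ |
| R2 | $\mathrm{out}(a,j-1)$ | end label of colour $b$, index $j$ | $n-1$ | $\{\mathrm{in}(b,j+1)\}$ |
| R3 | $\mathrm{out}(a,n+k)$ | $\mathrm{in}(b,n+k)$ | $1$ | $S$, if the $k$-th demand is $(a,b,S)$ |

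Each pair has at most one rule. If it has one, its indices differ by $0$ or $\pm1$.

Let $G_0$ be the following finite labelled graph.

- It has a cycle of $M$ points labelled $\mathrm{out}(a_0,i)$, with increasing indices. A point $x_0$ labelled $a_0$ has an edge to index $1$.
- It has a cycle of $M$ points labelled $\mathrm{in}(b_0,j)$, with decreasing indices. Index $1$ has an edge to a point $z_0$ labelled $b_0$.
- A path of length $n+1$ with unlabelled interior leads from the first cycle to the second.

Use the labels and the points of $G_0$ as propositional variables. Let $\mathrm{Ax}$ say that the labels are mutually exclusive, that each point $g$ of $G_0$ implies its label (if any), and that $g\to\Diamond g'$ for each edge $(g,g')$. For each rule, let $\mathrm{Ax}$ also contain

$$X\to\neg\Diamond^iZ\quad(i<n),\qquad X\to\Box^p\big(\Diamond^{n-p}Z\to\textstyle\bigvee S\big).\tag{4}$$

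Put $\Phi=x_0\wedge\Box^{\le n+d}\mathrm{Ax}$.

### 4.2 Soundness and completeness of the encoding

**Lemma 4.1.** If $\Phi$ is satisfiable in a frame with property (2), then the interval system has a model.

*Proof.* By (2), $R^*=R^{\le n+d}$. Passing to a generated submodel and then to an elementary extension, we may assume that $\mathrm{Ax}$ holds everywhere and that the model is $\omega$-saturated.

For points $x,z$ labelled by colours $a,b$, write $x\ll_Pz$ if there are points

$$x\,R\,x_1\,R\cdots R\,x_P\;R^*\;z_P\,R\cdots R\,z_1\,R\,z$$

with $x_h$ labelled $\mathrm{out}(a,h)$ and $z_h$ labelled $\mathrm{in}(b,h)$. These relations are first-order definable and transitive, and they shrink as $P$ grows.

Put $E=n+dM$, and suppose $yR^*z_h$ with $h>E$. By the Chinese remainder theorem, there is $h'$ with $h-E<h'\le h-n$, of any prescribed residue modulo $M$, such that $yR^{n+ld}z_{h'}$ for some $l\ge0$. If the labels of $y$ and $z_{h'}$ have a rule, then (2) and (4) give a path of length $n$ between them whose $p$-th point has a label in $S$. The mirror statement holds for the points $x_h$.

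Now let $x\ll_{P'}z$ with $P'=P+(P+2)E$, and let $(a,b,S)$ be a demand. Apply R3 at a suitable $x_h$ with $h>P'-M$. This gives a point $u$ with colour in $S$. Starting from $u$, apply R1 $P$ times in succession to obtain $u\ll_Pz$. Apply R2 in the same way to obtain $x\ll_Pu$. Each application uses up at most $E$ points of the relevant path.

Let $\prec$ be the intersection of the relations $\ll_P$. By saturation, it satisfies all demands. The axioms for $G_0$ and saturation give an initial pair. $\square$

**Lemma 4.2.** If the interval system has a model, then $\Phi$ is satisfiable in a frame for $\mathbf T_n$.

*Proof.* Start with $G_0$. In a fair order, treat each pair $x,z$ that is joined by a path, but by none of length at most $n$. Add a fresh path of length $n$ from $x$ to $z$. If the labels of $x,z$ have a rule, give the $p$-th point $v$ of this path a label from $S$. Leave the other new points unlabelled.

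Such a step preserves reachability between old points. The only new path of length at most $n$ between old points is the fresh path itself.

We map each labelled point $y$ to a point $f(y)$ of the same colour in the given model, sending $G_0$ to the initial pair. We maintain three conditions, all true in $G_0$.

1. If a nonempty path joins labelled points $y,y'$, then $f(y)\preceq f(y')$. If $y$ has a start label and $y'$ an end label, then $f(y)\prec f(y')$.
2. A nonempty path of length less than $n$ from a labelled point to an out-point of index $i$ enters it from a point with a start label of index $i-1$. The mirror statement holds for in-points.
3. The formulas (4) hold.

For (1), put $f(v)=f(x)$ under R1 and $f(v)=f(z)$ under R2. Under R3 we have $f(x)\prec f(z)$. Let $f(v)$ be a witness for the demand, and label $v$ by its colour.

For (2), a new out-point is entered only from $x$. A short path from $v$ to an old out-point passes through $z$, which is not an out-point, and (2) applies to the remainder of the path. The mirror statement is similar.

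For (3), only paths of length at most $n$ with endpoint $v$ need checking. Under R1 and R3, such a path from $v$ to a labelled point ends at $z$ or at a successor of $z$. By (2), that successor has index one less than $z$.

Under R1 the index difference is therefore $2$ or $3$, so there is no rule. Paths into $v$ do not matter, since $v$ has no end label. The case of R2 is symmetric.

Under R3, $v$ has index $0$. Short paths from $v$ end at index $n+k$ or $n+k-1$. By repeated use of (2), short paths from labelled points into $v$ start at an index between $k+1$ and $n+k$. Again there is no rule.

Take the union of all stages and add a loop at every point. The resulting frame is reflexive and satisfies $R^*=R^n$. The formulas (4) still hold, since deleting loops shortens a path. Make each variable $g$ true only at $g$. Then $\Phi$ holds at $x_0$. $\square$

## 5. Anchored lossy machines

A process of the following machines is a tape stretched between two points, its anchors. There are two glitches: the tape may lose letters, and the anchors may drift apart.

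### 5.1 Machines and their models

An *anchored machine* has finitely many colours, each with an integer *rank* $\operatorname{rk}$. It has finitely many states $q$, each with a *level* $\ell(q)$, a number that is not a rank. It also has a finite tape alphabet, an initial state $q_0$, initial colours $a_0,b_0$ with $\operatorname{rk}a_0<\ell(q_0)<\operatorname{rk}b_0$, and finitely many instructions.

In a coloured structure, a *$q$-process* is a triple $(x,w,z)$, where $w$ is a word, $x\prec z$ and $\operatorname{rk}x<\ell(q)<\operatorname{rk}z$.

**Definition 5.1.** A *model* of the machine is a coloured structure with a set $\Pi_q$ of $q$-processes for each state $q$, subject to the following conditions.

- **Start.** Some $(x_0,\varepsilon,z_0)\in\Pi_{q_0}$ has anchors coloured $a_0,b_0$.
- **Glitches.** If $(x,w,z)\in\Pi_q$, then $\Pi_q$ contains every $q$-process $(x',w',z')$ with $x'\preceq x$, $z\preceq z'$ and $w'$ a subword of $w$.
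- **Instructions.** Every instruction is satisfied.

There are four kinds of instruction at a state $q$. The first three specify colours $a,b$, and concern each $(x,w,z)\in\Pi_q$ with anchors coloured $a,b$. All states they mention must have levels between $\operatorname{rk}a$ and $\operatorname{rk}b$.

- **Sweep** to $q'$ by a transducer $\tau$. We require $(x,w',z)\in\Pi_{q'}$ for every output $w'$ of $\tau$ on $w$.
- **Choice** from a set $Q'$ of states. We require $(x,w,z)\in\Pi_{q'}$ for some $q'\in Q'$. Thus $Q'=\varnothing$ forbids the process.
- **Split** at colour $c$ with new state $q'$, where $\ell(q')<\operatorname{rk}c<\ell(q)$. For each factorization $w=w_1w_2$, we require a point $u$ coloured $c$ with $(x,w_1,u)\in\Pi_{q'}$ and $(u,w_2,z)\in\Pi_q$.
- **Push** of colour $c$, where $\operatorname{rk}c>\ell(q)$. For each $(x,w,z)\in\Pi_q$ with $\operatorname{rk}z\ge\operatorname{rk}c$, we require $u\prec z$ coloured $c$ with $(x,w,u)\in\Pi_q$.

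Mirror images of splits and pushes are also allowed. The colours $a_0,b_0$ are never used as $c$.

### 5.2 Encoding machines in interval systems

**Theorem 5.2.** From an anchored machine one can compute, in polynomial time, an interval system that has a model iff the machine has one.

A tape will be a chain of points, rewritten by growing a new chain from one anchor while scanning the old chain. We must ensure that a growing chain never reads an unrelated tape.

**Tracks.** We build a finite directed graph of *tracks*. Each track $\theta$ is *left* or *right*. It has a state $q(\theta)$, the level $\ell(\theta)$ of that state, and a set of anchor colours. Each edge joins tracks of opposite kinds and carries a transducer, by default the one-state copying transducer.

Each state $q$ has a cycle $q^0\to q^1\to q^2\to q^3\to q^0$ of tracks with state $q$. The even tracks are left and allow all anchor colours of rank below $\ell(q)$. The odd tracks are right and allow all those of rank above $\ell(q)$.

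Each sweep or split has private tracks

$$q^1\to e_1\to e_2\to e_3\to (q')^1 .$$

Here $e_1,e_3$ are left with anchor colour $a$, and $e_2$ is right with anchor colour $b$. The tracks $e_1,e_2$ have state $q$, and $e_3$ has state $q'$. For a sweep, the edge $e_2\to e_3$ carries $\tau$. For a split, we add an edge $e_2\to q^0$. A choice is treated like a copying sweep with one track $e_3$ for each $q'\in Q'$. Mirror splits use the mirror construction, with $q^0$ and $q^1$ exchanged and likewise for $q'$.

Levels change only along the edges $e_2\to e_3$. This gives the following property.

> **(T)** There is no cycle of length two. If $\theta'$ reaches $\theta$ by at most two edges, the anchor colours of $\theta'$ have rank below $\ell(\theta)$ when $\theta'$ is left, and above $\ell(\theta)$ when $\theta'$ is right.

**Colours and demands.** The interval system has the colours of the machine, together with *tape colours* $(E,p,\delta,i,j)$. Here $E$ is an edge $\theta_0\to\theta_1$, $p$ is a state of its transducer, $\delta$ is a letter or $\varepsilon$, and $i,j\in\{0,1\}$. Such a colour *lies on* $\theta_1$, has letter $\delta$ and parity $i$, and is *accepting* if $p$ is. The bit $j$ remembers the parity of the last point scanned. One further accepting colour $\iota$ lies on $q_0^0$ and has letter $\varepsilon$ and parity $0$.

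There is a demand $(a_0,b_0,\{\iota\})$. We list the other demands for a left track $\theta_1$, a right push and an unmirrored split. The remaining cases are mirror images.

- **D1.** Between an anchor colour of $\theta_1$ and an accepting colour on $\theta_0$ of parity $j$, demand $(E,p_0,\varepsilon,0,j)$, where $p_0$ is initial. For the edges $e_2\to e_3$ of a choice, use a single demand offering all these colours as alternatives.
- **D2.** Between $(E,p,\delta,i,j)$ and a colour on $\theta_0$ of parity $j'$, demand $(E,p',\delta',1-i,j')$. Include this demand for each transition from $p$ to $p'$ that writes $\delta'$ and reads nothing. If $j'\neq j$, also include it for each such transition that instead reads the letter of the second colour.
- **D3.** For a push of $c$ at $q$, demand $c$ between any colour on $q^0$ and any machine colour of rank at least $\operatorname{rk}c$.
- **D4.** For a split at $c$, demand $c$ between any colour on $e_3$ and any colour on $e_2$.

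*Proof of Theorem 5.2, from the system to the machine.* A *record* on a track is a chain of points on that track with alternating parities and an accepting *tip*. The tip is the last point for a left track and the first point for a right track. The word of a record consists of the letters of its other points.

Let $\Pi_q$ contain the $q$-processes $(x,w,z)$ for which some record on one of $q^0,\dots,q^3$ lies between $x$ and $z$ and has $w$ as a subword. The start and glitch conditions hold.

By D1 and D2, a record between suitably coloured anchors can be passed along an edge. Idle transitions skip unwanted letters and supply a final tip. In particular, a record can be moved to any track in the cycle of its state. Passing it along private tracks satisfies sweeps and choices. Applying D3 to its tip satisfies pushes.

For a split, copy $w_1$ from $e_2$ to $e_3$ and add a tip. Apply D4 between that tip and the last point scanned. The new point $u$ has a record of $w_1$ before it and a record of $w_2$ after it. Pass these to $(q')^1$ and $q^0$.

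*From the machine to the system.* Fix a model of the machine. Start with a chain coloured $a_0,\iota,b_0$. In a fair order, meet each instance of D1–D4 by inserting a fresh point between the given pair and closing transitively. This never changes the relation between old points.

Call points with machine colours *anchor points*. We map each of them to a point $f(x)$ of the same colour in the fixed model, beginning with the anchors of the initial process.

A point $v$ on a left track is inserted between its *parent*, on the left, and its *source*, on the right. For a right track the sides are exchanged. The initial $\iota$-point has only a parent. The *trail* of $v$ consists of $v$ and its successive parents before the first anchor point, which is denoted $\operatorname{anc}(v)$. Let $w(v)$ be the word on this trail, read from left to right and omitting $v$ itself.

Points on left tracks are never right endpoints of demands. So everything below such a point is on its trail or is $\preceq\operatorname{anc}(v)$. The mirror statement holds for right tracks.

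We maintain the following conditions and their mirror images.

- **(I0)** If $x\prec z$ are anchor points, then $\operatorname{rk}x\le\operatorname{rk}z$ and $f(x)\prec f(z)$. Anchor points below a point on $\theta$ have rank below $\ell(\theta)$, and those above it have rank above $\ell(\theta)$.
- **(I1)** If $v$ is accepting on a left track $\theta$ and $z\succ v$ is an anchor point, then $(f(\operatorname{anc}v),w(v),f(z))\in\Pi_{q(\theta)}$.
- **(I2)** If $v$ is on a left track and has edge $\theta_0\to\theta_1$, then every point on $\theta_0$ above $v$ lies on the trail of the source of $v$.

Let $s_0$ be the source of the first point on the trail of such a $v$, and let $s$ be the source of $v$. By (I2), successive sources move along the trail of $s_0$. The parity test makes each reading step a strict move. Hence

$$\text{(the input read up to $v$)}\cdot w(s)\quad\text{is a subword of }w(s_0).\tag{5}$$

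*Insertion of a tape point.* Suppose $v$ is inserted on a left track, with edge $\theta_0\to\theta_1$ and source $s$. Put $x=\operatorname{anc}(v)$ and $z=\operatorname{anc}(s)$. The anchor points below $v$ are $\preceq x$, and those above it are $\succeq z$. So (T) gives (I0).

By (I1) for $s_0$, we have $(f(x),w(s_0),f(z))\in\Pi_{q(\theta_0)}$. When starting a trail for a choice, select the alternative supplied by the fixed model for this process. If $v$ is accepting, then (5), closure under losses and the relevant instruction give $(f(x),w(v),f(z))\in\Pi_{q(\theta_1)}$. On the edge $e_2\to e_3$ of a split, use the factorization $w(v)\varepsilon$ and let the new anchor drift to $f(z)$. Further drift gives (I1).

For (I2) at $v$, a point on $\theta_0$ above $s$ but outside its trail would lie above $z$. This contradicts (I0), since $\operatorname{rk}z>\ell(\theta_0)$.

We must also check (I2) at an old point $r\succ v$ with an edge $\theta_1\to\theta_2$. We have $r\succeq s$. Since $\theta_2\ne\theta_0$, the point $r$ is not on the trail of $s$, so $r\succ z$. By (I0), $\operatorname{rk}z<\ell(\theta_2)$, contrary to (T). So no such $r$ exists.

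*Insertion of an anchor point.* Suppose D3 inserts $u$ between a tape point $v$ and an anchor point $z$. Put $x=\operatorname{anc}(v)$. By (I1), the push applies to $(f(x),w(v),f(z))$. Let $f(u)$ be its witness.

Suppose instead that D4 inserts $u$ between $v$ and $r$. Put $x=\operatorname{anc}(v)$ and $z=\operatorname{anc}(r)$. By (I1), (I2) and (5), we have $(f(x),w(v)w(r),f(z))\in\Pi_q$. Let $f(u)$ witness the split at this factorization.

In both cases, the points below $u$ are on the trail of $v$ or are $\preceq x$. Those above $u$ are $\succeq z$ or, for D4, on the trail of $r$. The rank conditions on the instruction give (I0). On the trails, (I1) follows from the choice of $f(u)$ and closure under losses. Elsewhere it follows by drift from $f(x)$ or $f(z)$. Condition (I2) is unaffected.

The union of all stages is a model of the interval system. $\square$

## 6. Lower (and tight) bounds

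Fix $k\ge2$ and a deterministic Turing machine $\mathcal M$ with a fixed input. We construct an anchored machine that has no model if $\mathcal M$ accepts within space $V(k)$, and has a model if $\mathcal M$ does not accept.

### 6.1 Navigators

A *navigator* has finitely many labelled states. Its configurations are pairs $(p,w)$ of a state and a word, and $(p,w)$ has the label $\lambda(p)$.

A *branching* state has two successor states and leaves the word unchanged. Any other state has transitions given by length-preserving transducers, with at most one successor for each configuration.

There are four special states: $p_0$, *ready*, *final* and *alarm*. The last two have no transitions. Only *final* has the label $\checkmark$. It is entered only from *ready*, whose sole transition leaves the word unchanged. Let $I_t$ be the configuration with state $p_0$ and a blank tape of length $t$.

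In a labelled transitive structure, *simulation* is the least relation satisfying the following clause. A point $y$ simulates a configuration $c$ if they have the same label and either

- $c$ is final, or
- $c$ has a successor, and each successor of $c$ is simulated by some $y'\succeq y$.

In particular, this applies to configurations ordered by reachability.

**Lemma 6.1.** Let $t^*$ be as in Lemma 2.4. From $k$, $\mathcal M$ and its input one can compute, primitive recursively, a navigator with these properties.

1. For $t\le t^*$, all maximal runs from $I_t$ are finite and end in *final*. For $t>t^*$, no run from $I_t$ reaches *final*.
2. If $\mathcal M$ accepts within space $V(k)$, then *alarm* is reachable from $I_{t^*+1}$. If $\mathcal M$ does not accept, it is reachable from no $I_t$.
3. If $s<t$, no configuration reachable from $I_t$ simulates $I_s$.

*Proof.* Keep the input of $\mathcal M$ and $O(t_0)$ further bits in the finite control. The navigator can then carry out the computation of Lemma 2.4 on a tape of length $t$.

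If $t>t^*$, it runs $\mathcal M$ in space $t$ and enters *alarm* upon acceptance. Otherwise it follows a branch of $X_t$, choosing children by branching states. At a leaf it enters *ready* and then *final*. Until *final*, its label records the label and the depth parity of the current node. During the initial computation, the current node is the root. This gives (1) and (2).

For (3), a simulation would force $s,t\le t^*$ by (1). Choose a configuration for each node of $X_s$, so that the configuration of a child is reachable from that of its parent. The simulation assigns to these configurations current nodes of $X_t$. The resulting map preserves labels and the weak ancestor order. It also preserves depth parity, so it is strict. Thus $X_s\le X_t$, contrary to badness. $\square$

### 6.2 The machine

The machine builds copies of the navigator's computation trees, called *markers*. There are two classes of markers, $\kappa\in\{0,1\}$, and we write $\bar\kappa=1-\kappa$. A marker of class $\bar\kappa$ is tested with the help of new markers of class $\kappa$.

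Superscripts $+$ and $-$ indicate the right and left sides. The right colours and their ranks are

$$\mathsf{hold}^+,\ \mathsf{star}^+_\kappa:\ 1,\qquad \mathsf{root}^+_\kappa,\ \mathsf{node}^+_\lambda:\ 2,\qquad \mathsf{end}^+:\ 3,$$

where $\lambda$ ranges over navigator labels. The left colours have the opposite ranks. In an instruction for class $\kappa$, *key* stands for either $\mathsf{hold}$ or $\mathsf{star}_\kappa$, and *base* stands for either $\mathsf{end}$ or $\mathsf{root}_{\bar\kappa}$.

The tape alphabet contains that of the navigator and three tokens: $\mathtt a$ (active), $\mathtt b$ (a copy) and $\mathtt r$ (reserve). We write $|w|_{\mathtt a}$ for the number of occurrences of $\mathtt a$ in $w$. The initial state is Start, with colours $\mathsf{end}^-,\mathsf{end}^+$.

The instructions are those in the table and their mirror images. Mirroring exchanges the two anchors, exchanges $+$ and $-$, and negates levels.

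| State | Level | Anchor colours | Instruction |
|---|---|---|---|
| Start | $0$ | $\mathsf{end}^-,\mathsf{end}^+$ | Sweep to $\mathrm{Test}_0$, writing any word in $\mathtt r^*$. |
| $\mathrm{Test}_\kappa$ | $0$ | | Push $\mathsf{star}^-_\kappa$. |
| | | $\mathsf{star}^-_\kappa$, base$^+$ | Copy to $\mathrm{Boot}^+_\kappa$. |
| $\mathrm{Boot}^+_\kappa$ | $0$ | key$^-$, base$^+$ | Sweep to $\mathrm{Fork}^+_\kappa$: erase each $\mathtt b$, replace each $\mathtt a$ by $\mathtt{ab}$, and replace one $\mathtt r$ by $\mathtt a$. |
| | | key$^-$, $\mathsf{root}^+_{\bar\kappa}$ | Sweep to $\mathrm{Walk}^+_{\kappa,p_0}$, writing only one blank per $\mathtt a$. |
| $\mathrm{Fork}^+_\kappa$ | $3/2$ | key$^-$, base$^+$ | Sweep to $\mathrm{Fork}^+_\kappa$, swapping two adjacent letters. |
| | | key$^-$, base$^+$ | Split at $\mathsf{hold}^+$ with new state $\mathrm{Boot}^-_\kappa$. |
| | | $\mathsf{hold}^+,\mathsf{end}^+$ | Sweep to $\mathrm{Root}^+_\kappa$, writing only one blank per $\mathtt b$. |
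| $\mathrm{Root}^+_\kappa$ | $5/2$ | | Push $\mathsf{root}^+_\kappa$. |
| | | $\mathsf{root}^+_\kappa,\mathsf{end}^+$ | Copy to $\mathrm{Gen}^+_{\kappa,p_0}$. |
| $\mathrm{Gen}^+_{\kappa,p}$ | $5/2$ | | Push $\mathsf{node}^+_{\lambda(p)}$. |
| | | $\mathsf{node}^+_{\lambda(p)},\mathsf{end}^+$ | Generator step. |
| $\mathrm{Walk}^+_{\kappa,p}$ | $0$ | key$^-$, $\mathsf{node}^+_{\lambda(p)}$ | Walker step. |
| $\mathrm{Check}^+_{\kappa,\ell}$ | $\ell\in\{0,5/2\}$ | $\mathsf{star}^-_\kappa,\mathsf{end}^+$ | Choice from $\varnothing$. |
| | | $\mathsf{root}^-_\kappa,\mathsf{end}^+$ | Sweep to $\mathrm{Test}_{\bar\kappa}$, replacing a word of length $i+1$ by $\mathtt r^{i}$. |

The *generator step* depends on $p$.

- For $p=\textit{ready}$, it is the choice from $\{\mathrm{Gen}^+_{\kappa,\textit{final}},\mathrm{Check}^+_{\kappa,5/2}\}$.
- For $p=\textit{alarm}$, it is the choice from $\{\mathrm{Check}^+_{\kappa,5/2}\}$.
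- Otherwise it consists of one sweep to $\mathrm{Gen}^+_{\kappa,p'}$ for each transition from $p$ to $p'$, including branching transitions.

The *walker step* also depends on $p$.

- For a branching state, it is the choice between the two corresponding Walk states.
- For $p=\textit{final}$, it is the choice from $\{\mathrm{Check}^+_{\kappa,0}\}$.
- Otherwise it consists of one sweep to $\mathrm{Walk}^+_{\kappa,p'}$ for each transition from $p$ to $p'$.

Thus a model can decline to place a $\checkmark$ only by surviving a check. This will be possible only when the tape has lost a letter.

### 6.3 Acceptance excludes a model

**Lemma 6.2.** If $\mathcal M$ accepts within space $V(k)$, the machine has no model.

*Proof.* Suppose it has a model, with initial anchors $x_0,z_0$. We consider only points between these, so an anchor can always drift to $x_0$ or $z_0$ on its own side.

Regard $\mathsf{node}^+_\lambda$ as carrying the label $\lambda$. A right root is a *$t$-marker* if some point above it simulates $I_t$. A point $x$ is *$t$-certified on the left*, for class $\kappa$, if some $x'\preceq x$ is

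- coloured $\mathsf{star}^-_\kappa$, when $t=0$;
- a $(t-1)$-marker coloured $\mathsf{root}^-_\kappa$, when $t>0$.

Use the mirror definitions on the other side. We prove the following statements and their mirror images, for both classes.

- $(A_t)$ No process in a state $\mathrm{Check}^+_{\kappa,\ell}$ has a tape of length $t$ and a $t$-certified left anchor.
- $(B_t)$ Suppose $(x,w,z)$ is in $\mathrm{Boot}^+_\kappa$, where $x$ is $t$-certified and has a key colour, $z$ has a base colour, $|w|_{\mathtt a}=t$ and $|w|_{\mathtt r}\ge1$. Then some $(x,w',u)$ is in $\mathrm{Boot}^-_\kappa$, where $u$ is coloured $\mathsf{hold}^+$ and is $(t+1)$-certified on the right, and $w'$ has one more $\mathtt a$ and one less $\mathtt r$.
- $(C_t)$ No process $(x_0,\mathtt r^t,z)$ in $\mathrm{Test}_\kappa$ has as $z$ a right $t$-marker of class $\bar\kappa$.

The induction proves $(A_t)$ for $t\le t^*+1$, and $(B_t)$ and $(C_t)$ for $t\le t^*$.

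*Proof of $(A_t)$.* Let the anchors drift to the certifying point and to $z_0$. For $t=0$ the empty choice is violated. For $t>0$ the sweep contradicts the mirror image of $(C_{t-1})$.

*Proof of $(B_t)$.* Sweep to Fork, move all $t$ tokens $\mathtt b$ to the right, and split just before them. This gives $u$ and the required Boot process.

The other process continues through Root to Gen. It reaches the configuration $I_t$ with a root $y\succ u$ as its left anchor. All later left anchors lie above $x$, so they are $t$-certified. By $(A_t)$, each choice at *ready* must lead to *final*.

Now use induction on the finite computation tree below $I_t$. At each configuration, the node pushed by Gen simulates that configuration. So $y$ is a $t$-marker, and it certifies $u$.

*Proof of $(C_t)$.* Push a star, on the left if $t$ is even and on the right if $t$ is odd. Enter Boot and apply $(B_0),\dots,(B_{t-1})$ on alternating sides. After each application, let the old key anchor drift back to $x_0$ or $z$.

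We reach $\mathrm{Boot}^+_\kappa$ with $t$ tokens $\mathtt a$, a $t$-certified left anchor and right anchor $z$. Enter Walk at $I_t$. As $z$ is a $t$-marker, the right anchor can drift at every step to a point simulating the current configuration, whichever choices the model makes. The run ends in *final* and enters Check with a tape of length $t$. This contradicts $(A_t)$.

Finally, pass from Start to $\mathrm{Test}_0$ with tape $\mathtt r^{t^*+2}$. Push a star and apply $(B_0),\dots,(B_{t^*})$. One more fork starts a generator at $I_{t^*+1}$, with a $(t^*+1)$-certified anchor. By Lemma 6.1 it reaches *alarm* and enters Check. This contradicts $(A_{t^*+1})$. $\square$

### 6.4 Non-acceptance yields a model

**Lemma 6.3.** If $\mathcal M$ does not accept, the machine has a model.

*Proof.* We define a reflexive structure with a least point $x_0$ and a greatest point $z_0$, coloured $\mathsf{end}^-$ and $\mathsf{end}^+$. We describe the right side; the left side is its mirror image.

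**Markers.** For each class $\kappa$ and *index* $t\ge0$, there is a marker with the following points.

- It has a root, coloured $\mathsf{root}^+_\kappa$, below all its other points.
- It has the configurations reachable from $I_t$, ordered by reachability and coloured $\mathsf{node}^+_\lambda$ according to their labels.
- For each $\lambda\ne\checkmark$ it has a *void* point coloured $\mathsf{node}^+_\lambda$, above every point of the marker.

No void point lies below a $\checkmark$, so void points simulate nothing. By Lemma 6.1(3),

$$\text{no point of a marker of index $t$ simulates $I_s$ for $s<t$.}\tag{6}$$

**Holders.** A *target* for class $\kappa$ is either empty or a marker of class $\bar\kappa$, on either side. For each $\kappa$, index $t\ge-1$ and target $\gamma$, there is a *holder*. Its colour is $\mathsf{star}^+_\kappa$ if $t=-1$, and $\mathsf{hold}^+$ otherwise.

This holder lies below the right marker of class $\kappa$ and index $t$, if $t\ge0$. It also lies below $\gamma$, if $\gamma$ is on the right. Markers and holders on the same side are otherwise unrelated.

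**Links.** A left marker or holder lies entirely below a right marker or holder in exactly these cases:

- they have the same class, their indices differ by at most $1$, and their targets agree if both are holders;
- they are markers of different classes;
- one is a holder and the other is its target.

Anything linked to a right holder is linked to the markers above that holder, and symmetrically. Hence $\prec$ is transitive.

**Processes.** For a class $\kappa$ and target $\gamma$, let $K$ be the index of $\gamma$, or $\infty$ if $\gamma$ is empty. The *scope* of $\gamma$ consists of $x_0$, $z_0$, the points of $\gamma$, the markers of class $\kappa$, and the holders of class $\kappa$ with target $\gamma$.

For a left anchor $x$ in this scope, put

$$\operatorname{cap}(x)=\begin{cases}s+1&\text{if $x$ is on the left side, of class $\kappa$ and index $s$},\\ s&\text{if $x$ is a right holder of index $s$},\\ \infty&\text{if $x=x_0$ or $x\in\gamma$}.\end{cases}$$

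Drift of the anchors in the first three cases below stays in the scope and does not decrease $\operatorname{cap}$. Start contains only its initial process. The other sets are as follows, together with their mirror images.

- **Test$_\kappa$.** For some $\gamma$, both anchors are ends, points of $\gamma$ or stars in its scope, and $w=\mathtt r^i$ with $i<K$.
- **Boot$^+_\kappa$.** Both anchors lie in the scope of some $\gamma$, with $|w|_{\mathtt a}\le\operatorname{cap}(x)$ and $|w|_{\mathtt a}+|w|_{\mathtt r}<K$.
- **Fork$^+_\kappa$.** Both anchors lie in the scope of some $\gamma$, with $|w|_{\mathtt b}\le\operatorname{cap}(x)$, $|w|_{\mathtt a}\le\operatorname{cap}(x)+1$ and $|w|_{\mathtt a}+|w|_{\mathtt r}<K$.
- **Root$^+_\kappa$.** Take the glitch closure of the triples $(x,w,z_0)$, where $x$ is the right root of class $\kappa$ and some index $t$, and $w$ consists of $t$ blanks.
- **Gen$^+_{\kappa,p}$.** Take the glitch closure of two kinds of triples $(x,w,z_0)$, with $x$ in a right marker of class $\kappa$ and some index $t$. In an *intact* triple, $x$ is the configuration $(p,w)$. In a *damaged* triple, $x$ is void, $|w|<t$ and $p\ne\textit{final}$.
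- **Walk$^+_{\kappa,p}$.** Take the glitch closure of two kinds of triples $(x,w,z)$, with $x$ a left holder of class $\kappa$ and index $s$, and $z$ in its target, which is on the right. In a *damaged* triple, $|w|\le s$. In an *intact* triple, $|w|=s+1$ and no $z'\succeq z$ simulates $(p,w)$.
- **Check$^+_{\kappa,\ell}$.** Every $x'\preceq x$ coloured $\mathsf{root}^-_\kappa$ or $\mathsf{star}^-_\kappa$ has index at least $|w|$.

All these sets are closed under glitches. It remains to check the instructions.

*Start and Test.* For Start, use the empty target. For a push in Test, use the star with target $\gamma$. A star has cap $0$ and the tape contains no $\mathtt a$, so the sweep to Boot is satisfied.

*Boot.* The sweep to Fork gives the stated inequalities. In the sweep to Walk, $x$ is a holder of some index $s$, and $z$ is the root of $\gamma$. The new tape has length $i\le s+1$, with $i<K$. If $i\le s$, the new triple is damaged. Otherwise it is intact by (6).

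*Fork.* Swaps preserve the inequalities. At a split, $x$ is a left holder of some index $s$, and $z$ is $z_0$ or the root of $\gamma$. Choose the right holder with index $s+1$ and target $\gamma$. Both resulting processes satisfy their inequalities. In the sweep to Root, a right holder of index $t$ gives at most $t$ blanks, and it lies below the root of index $t$.

*Root.* Push the root from the definition of this set. The sweep to Gen gives a process in the closure of an intact triple if there are $t$ blanks, and of a damaged triple otherwise.

*Gen.* Push the configuration in the intact case, and the void point with the required label in the damaged case. For $p\ne\textit{final}$, an intact triple that has lost a letter lies in the closure of a damaged one. Transitions therefore preserve the two cases.

At *ready*, choose Gen in the intact case and Check in the damaged case. By Lemma 6.1(2), only the damaged case occurs at *alarm*. In a damaged process, every left root or star of class $\kappa$ below $x$ has index at least $t-1\ge|w|$. So the process belongs to Check.

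*Walk.* Damaged triples stay damaged. At *final* they belong to Check, since a left root or star of class $\kappa$ below $x$ has index $s\ge|w|$.

If an instruction applies to an intact triple, then $z$ has the label of $(p,w)$ but does not simulate it. So $p$ is not *final*. If there are successors, one of them is not simulated above $z$. At a branching state choose that successor. At any other state it is the only successor. The new triple is intact.

*Check.* Stars have index $-1$, so the empty choice never applies. If the sweep applies, its left anchor is a root of index $s\ge|w|$. With that marker as target, the new process belongs to $\mathrm{Test}_{\bar\kappa}$, because $|w|-1<s$. $\square$

### 6.5 The main result

**Theorem 6.4.** Let $m>n\ge2$.

1. Every logic between $\mathbf K_{m,n}$ and $\mathbf T_n$, and every logic between $\mathbf{wTr}_n$ and $\mathbf T_n$, is $\mathbf F_{\varphi_\omega(0)}$-hard.
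2. The logics $\mathbf K_{m,n}$ and $\mathbf{Tr}_n$ are $\mathbf F_{\varphi_\omega(0)}$-complete.

*Proof.* Let $L$ be a logic as in (1), and let $\mathcal M$ decide a problem in time $V(p(|y|))$. Given $y$, put $k=p(|y|)$. Construct the anchored machine of Section 6.2, its interval system from Theorem 5.2, and the formula $\Phi$ of Section 4.1. This construction is primitive recursive.

If $\mathcal M$ accepts $y$, the interval system has no model by Lemma 6.2. By Lemma 4.1 and Kripke completeness, $\neg\Phi$ belongs to the lower endpoint of the interval of logics, and hence to $L$.

If $\mathcal M$ does not accept $y$, Lemmas 6.3 and 4.2 give $\neg\Phi\notin\mathbf T_n$, and hence $\neg\Phi\notin L$.

This proves (1). Together with Theorem 3.4, it gives (2). $\square$

**Corollary 6.5.** No logic in Theorem 6.4(1) belongs to $\mathbf F_\alpha$ for any $\alpha<\varepsilon_0$. Peano arithmetic does not prove the termination of any algorithm deciding such a logic.

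*Proof.* The classes $\mathbf F_\alpha$ with $\omega\le\alpha<\varepsilon_0$ are closed under primitive recursive reductions and form a strict hierarchy [Sch16]. They all lie in $\mathbf F_{\varphi_\omega(0)}$, which gives the first claim. The second follows because every provably total recursive function of Peano arithmetic is eventually bounded by some $F_\alpha$ with $\alpha<\varepsilon_0$ [FW98]. $\square$

## 7. Conclusion

### 7.1 Summary of the bounds

| Logic ($m>n\ge2$) | Lower bound | Upper bound |
|---|---|---|
| $\mathbf{K4}$ | PSPACE [Lad77] | PSPACE [Lad77] |
| $\mathbf K_{m,n}$ and $\mathbf{Tr}_n$ | $\mathbf F_{\varphi_\omega(0)}$ (Theorem 6.4) | $\mathbf F_{\varphi_\omega(0)}$ (Theorem 3.4) |
| $\mathbf{wTr}_n$ and $\mathbf T_n$ | $\mathbf F_{\varphi_\omega(0)}$ (Theorem 6.4) | not treated here |

For $\mathbf K_{m,n}$ and $\mathbf{Tr}_n$, global consequence has the same complexity as theoremhood. Indeed, $\psi$ globally entails $\chi$ iff $\Box^{\le m}\psi\to\chi$ is a theorem.

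### 7.2 Open problems

The proof of Lemma 3.1 uses $0\notin J$. A replacement path of length zero identifies two points, which our trees do not record.

**Open problem 1.** Is $\mathbf{wTr}_n$ in $\mathbf F_{\varphi_\omega(0)}$ for $n\ge2$?

In both bounds, the index $k$ of the Veblen function is governed by the number of labels. The reduction, however, uses many auxiliary colours.

**Open problem 2.** What is the least number of colours with which interval systems require refutations whose lengths reflect the ordinal $\varphi_k(0)$?

## References

[BCW94] W. Buchholz, A. Cichon and A. Weiermann, A uniform approach to fundamental sequences and hierarchies, *Mathematical Logic Quarterly* 40 (1994).

[BRV01] P. Blackburn, M. de Rijke and Y. Venema, *Modal Logic*, Cambridge University Press, 2001.

[CZ97] A. Chagrov and M. Zakharyaschev, *Modal Logic*, Oxford University Press, 1997.

[Dvo24] L. Dvorkin, Finite model property of pretransitive analogues of (w)K4 and GL, arXiv:2407.08465.

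[FW98] M. Fairtlough and S. Wainer, Hierarchies of provably recursive functions, in *Handbook of Proof Theory*, Elsevier, 1998.

[Gab72] D. Gabbay, A general filtration method for modal logics, *Journal of Philosophical Logic* 1 (1972).

[GGRS25] N. Galatos, V. Greati, R. Ramanayake and G. St. John, Complexities of well-quasi-ordered substructural logics, arXiv:2504.21674.

[Knu25] S. B. Knudstorp, Knocking down boxes: the FMP for $\mathbf K\oplus\Box^{m+k}p\to\Box^mp$, arXiv:2510.00864.

[KS17] A. Kudinov and I. Shapirovsky, Partitioning Kripke frames of finite height, *Izvestiya: Mathematics* 81 (2017); arXiv:1511.09092.

[Lad77] R. Ladner, The computational complexity of provability in systems of modal propositional logic, *SIAM Journal on Computing* 6 (1977).

[LM18] Z. Lin and M. Ma, The finite model property of quasi-transitive modal logic, arXiv:1802.09240.

[OL24] P. Ostropolski-Nalewaja and T. S. Lyon, Decidability of quasi-dense modal logics, *LICS 2024*; arXiv:2405.10094.

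[Pia26] M. Piazza, A Kruskal decision procedure for intuitionistic modal logic IK4, arXiv:2608.10283.

[Sch10] Ph. Schnoebelen, Revisiting Ackermann-hardness for lossy counter machines and reset Petri nets, *MFCS 2010*.

[Sch16] S. Schmitz, Complexity hierarchies beyond elementary, *ACM Transactions on Computation Theory* 8 (2016).

[SS11] S. Schmitz and Ph. Schnoebelen, Multiply-recursive upper bounds with Higman's lemma, *ICALP 2011*.

[WZ07] F. Wolter and M. Zakharyaschev, Modal decision problems, in *Handbook of Modal Logic*, Elsevier, 2007.
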